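# Confidence Intervals for Sparse High-Dimensional VAR Models Beyond the Square-Root Sparsity Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse vector autoregressions (VARs) are used to infer directed networks from time series in economics and neuroscience. A network with $d$ nodes and $s$ edges can be estimated from $T$ observations once $s\log d\ll T$. Available confidence intervals for a single edge, however, cover all such networks only when $s\log d\ll\sqrt T$. This barrier is unavoidable in linear regression with unknown design covariance, and it has been unclear whether the same is true for VARs. We resolve the question for Gaussian VARs with uncorrelated noise components. For $s\log d\lesssim T/(\log T)^2$ and $s\le d^{1/2-\zeta}$, the minimax length of a confidence interval is of order $T^{-1/2}+s(\log d/T)^{3/2}$ at lag order one, and $T^{-1/2}+s\log d/T$ at every higher order. First-order models therefore admit root-$T$ inference almost up to the threshold for consistent estimation. We give a polynomial-time algorithm that attains both rates, prove asymptotic normality in the first-order case, and identify the optimal asymptotic variance beyond the barrier.

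**Keywords:** High-Dimensional Time Series; Granger Causality; Minimax Rates; Kalman Filter.

## 1 Introduction

Many questions about a multivariate time series concern one directed effect. An economist may ask whether the return of one bank helps to predict that of another, and a neuroscientist may ask the same about two brain regions. In a vector autoregression, such a Granger-causal effect is a single entry of a coefficient matrix. When the number of series $d$ is large relative to the number of time points $T$, these matrices are usually assumed to have at most $s$ nonzero entries. The lasso then estimates them with Frobenius error of order $(s\log d/T)^{1/2}$ (Basu and Michailidis, 2015; see also Kock and Callot, 2015).

For independent data, confidence intervals need much more sparsity than estimation does. The debiased lasso gives intervals of length $T^{-1/2}$ when $s\log d=o(\sqrt T)$ (Zhang and Zhang, 2014; van de Geer et al., 2014; Javanmard and Montanari, 2014). With unknown design covariance this cannot be improved, since the minimax length is $T^{-1/2}+s\log d/T$ (Cai and Guo, 2017). The same rate governs Gaussian graphical models (Ren et al., 2015). The barrier disappears if the design covariance is known (Javanmard and Montanari, 2018; Bellec and Zhang, 2022).

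Debiasing has been extended to time series by Neykov et al. (2018), Zheng and Raskutti (2019), Krampe et al. (2021), Deshpande et al. (2023) and Adamek et al. (2023), among others. As far as we know, all root-$T$ guarantees for sparse VARs with $d>T$ need the equation of interest to have $o(\sqrt T)$ nonzero coefficients. The regression theory does not say whether this is necessary. The design covariance of a VAR is unknown, so the methods for known covariance do not apply. It is also determined by the model parameters, so it cannot be perturbed freely, as it is in the regression lower bound.

In this paper we determine the minimax length for stable Gaussian VARs of order $p$ with $s$ nonzero coefficients and unknown diagonal noise covariance. Under the conditions of Theorem 3.8, it is of order
$$
\frac1{\sqrt T}+s\Big(\frac{\log d}{T}\Big)^{3/2}\quad\text{if }p=1,\qquad\qquad \frac1{\sqrt T}+\frac{s\log d}{T}\quad\text{if }p\ge2. \tag{1}
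$$
For $p=1$ and $d$ polynomial in $T$, the range of root-$T$ inference thus grows from $s\ll\sqrt T/\log T$ to $s\lesssim T/(\log T)^3$. In this range we also estimate the whole coefficient matrix with entrywise error $O((\log d/T)^{1/2})$. No sparsity of the inverse covariance matrix and no minimum signal strength is assumed. Crossing the barrier does have a cost in the asymptotic variance, which we determine exactly.

Our algorithm keeps $O(s)$ of the series and treats the others as hidden. The retained series then have infinite memory, which we truncate at $O(\log T)$ lags. Li et al. (2022) use windows of this length in Markov-switching VARs, both to make a filter forget its initial state and to reduce to independent samples by blocking (Yu, 1994). We apply this technique to a Kalman filter. That extra lags absorb paths through latent nodes is known from Salehkaleybar et al. (2018) and Nozari et al. (2018). Our estimating equation is related to lag augmentation (Montiel Olea and Plagborg-Møller, 2021), and we fit its two nuisance parameters on separate samples, as in Newey and Robins (2018). The new step is to show that the bias of the lag-one coefficient is bounded by a sum over walks of *odd* length in the graph of omitted edges. A graph with $s$ edges has few such walks between two given nodes, which explains the exponent $3/2$.

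Section 2 describes the model and the algorithm. Section 3 states the upper and lower bounds, and Section 4 discusses their scope. The proofs are outlined in Appendix A and given in full in Appendices B to D. Appendix E lists the published results that we use.

**Notation.** For a matrix, $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_\infty$ are the spectral norm, the Frobenius norm and the largest absolute entry. Absolute values, positive parts and the relation $\le$ act entrywise, while $\preceq$ is the semidefinite order. Index sets used as subscripts select subvectors and submatrices. The positive constants $c,C$ may change from line to line. They depend only on the fixed quantities $p,M,\zeta,\alpha$ introduced below.

## 2 Estimation of a Single Coefficient in Sparse VAR Models

### 2.1 Sparse VAR model

We observe $Y_1,\dots,Y_T\in\mathbb R^d$ from the stationary process
$$
Y_t=\sum_{k=1}^pB_kY_{t-k}+\epsilon_t,\qquad \epsilon_t\overset{iid}{\sim}N(0,D),\qquad D=\operatorname{diag}(\sigma_1^2,\dots,\sigma_d^2). \tag{2}
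$$
The order $p$ is fixed. Write $B=(B_1,\dots,B_p)$, $\theta=(B,D)$ and $A(z)=I-\sum_kB_kz^k$. A nonzero entry $(B_k)_{ij}$ is an *edge* $j\to i$ at lag $k$, with endpoints $i$ and $j$. The target is $b=(B_\ell)_{12}$ for a given $\ell\le p$.

### 2.2 A screening and projection algorithm

Let $L=\lceil C_0\log T\rceil$, where $C_0$ is a sufficiently large constant. Fix a set $V$ of retained nodes and an entry $(i,j,\ell)$, and put $U=V\cup\{j\}$. Split the coordinates of $(Y_{U,t-1},\dots,Y_{U,t-L})$ into $z_t=Y_{j,t-\ell}$ and the vector $w_t$ of all the others. Let $\xi_t=z_t-\gamma^\top w_t$ be the residual of the population regression of $z_t$ on $w_t$. The coefficient of $z_t$ in the regression of $Y_{i,t}$ on $(z_t,w_t)$ is
$$
b_V(i,j,\ell)=\mathbb E[\xi_tY_{i,t}]/\mathbb E[\xi_t^2]. \tag{3}
$$

Least squares on consecutive observations can be badly biased when there are more than $\sqrt T$ regressors (Mikusheva and Sølvsten, 2023). We therefore estimate (3) from two separate pieces of data.

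- The first piece consists of $n_0$ well-separated *windows* of length $L$. Each gives one copy of $(z_t,w_t)$, and $\hat\gamma$ is the least squares estimate from these copies.
- The second piece is a *run* of $n$ consecutive times $t$, together with their $L$ predecessors.

Given a preliminary estimate $\hat B$, set $\hat\xi_t=z_t-\hat\gamma^\top w_t$ and $R_t=Y_{i,t}-\sum_k(\hat B_k)_{iU}Y_{U,t-k}$. With sums taken over the run, define
$$
\tilde b_V(i,j,\ell)=(\hat B_\ell)_{ij}+\frac{\sum_t\hat\xi_tR_t}{\sum_t\hat\xi_tz_t}. \tag{4}
$$

It remains to choose $V$. For a coefficient array $\tilde B$, let $\mathcal V(\tilde B)$ be the set of endpoints of its $s$ entries that are largest in absolute value. The lasso controls only the Frobenius norm of the omitted edges. For $p=1$ we need to control each of them, so we apply (4) repeatedly to improve $V$.

> **Algorithm 1** (Screening and projection).
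>
> **Input:** $Y_1,\dots,Y_T$, a sparsity bound $s$ and a pilot size $N\le T/2$.
>
> 1. Divide the first $N$ observations into four equal parts.
> 2. Compute the lasso estimate $\hat B$ from the first part. Set $V=V_0=\mathcal V(\hat B)$.
> 3. If $p=1$, divide the second part into $J=\lceil\log_2T\rceil$ equal batches, and let the third part be batch $J+1$. For each batch in turn:
>    - cut its first half into windows and use its second half as the run;
>    - compute $\tilde B_{ij}=\tilde b_V(i,j,1)$ for all $i,j$;
>    - update $V\leftarrow V_0\cup\mathcal V(\tilde B)$.
> 4. Compute $\hat b=\tilde b_V(1,2,\ell)$, with windows from the fourth part and the run from the last $T-N$ observations.
>
> **Output:** $\hat b$ and, if $p=1$, the last matrix $\tilde B$.

We discard $L$ observations between any two of the segments used, which are the lasso sample, the windows and the runs. The lasso penalty is specified in Lemma E.1. The computation consists of one lasso fit, $O(d\log T)$ least squares fits and $O(d^2\log T)$ ratios of the form (4).

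## 3 Theoretical Guarantees

### 3.1 Stability and temporal dependence

Fix $M\ge2$ and $\zeta\in(0,1/2)$. The parameter space $\Theta_p(s)$ consists of the models (2) that satisfy the next two assumptions.

**Assumption 1** (Sparsity). The array $B$ has at most $s$ nonzero entries, where $3\le s\le\min(d^2,T)$.

**Assumption 2** (Stability). For all $k$ and $j$, $\|B_k\|_2\le M$ and $M^{-1}\le\sigma_j^2\le M$. For all complex $|z|\le1+1/M$, the matrix $A(z)$ is invertible and $\|A(z)^{-1}\|_2\le M$.

Every fixed stable VAR with positive noise variances satisfies Assumption 2 for some $M$. We call $u_t=\sum_{k=0}^qa_k^\top Y_{t-k}$ a *filter of order $q$*, and write $|u|=(\sum_k\|a_k\|_2^2)^{1/2}$.

**Lemma 3.1** (Dependence). *Under Assumptions 1 and 2, the following hold for large $T$.*

*(a) The covariance matrix of any finite collection of distinct variables $Y_{j,t}$ has eigenvalues in $[c,C]$.*

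*(b) Let $u$ and $v$ be filters of orders at most $L$ and $p$, and let $1\le x\le n/L$. With probability at least $1-2e^{-x}$,*
$$
\Big|\frac1n\sum_{t=1}^nu_tv_t-\mathbb E[u_tv_t]\Big|\le C|u||v|\sqrt{x/n}.
$$

*(c) The joint law of segments of $Y_1,\dots,Y_T$ separated by gaps of length $L$ is within total variation distance $1/T$ of the product of their laws.*

By (c), we may and do treat the segments in Algorithm 1 as independent.

### 3.2 Statistical analysis of the algorithm

The error of (4) is the sum of an approximation error $b_V-(B_\ell)_{ij}$ and a statistical error $\tilde b_V-b_V$. Let $E(V)$ be the array of omitted edges, obtained from $B$ by setting to zero the entries with both endpoints in $V$.

**Lemma 3.2** (Approximation error). *Suppose that Assumptions 1 and 2 hold and that $E=E(V)$ satisfies $\|E\|_F\le c$. Then*
$$
|b_V(i,j,\ell)-(B_\ell)_{ij}|\le C\|E\|_F^2 . \tag{5}
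$$
*If $p=1$, then with $W=2M(|E|+|E|^\top)$ we also have*
$$
|b_V(i,j,1)-B_{ij}|\le\sum_{k\ge1}(W^{2k+1})_{ij}+\frac1T. \tag{6}
$$

To see why no quadratic term appears in (6), note that each edge of a first-order model takes exactly one time step. A path of two edges between $j$ and $i$ links them at lag zero or two. It cannot imitate an effect at lag one.

**Lemma 3.3** (Odd walks). *In the setting of (6), let $\mu>0$ satisfy $s\mu^2\le c$. There is a matrix $Z\ge0$ such that, for all $i,j$,*
$$
\sum_{k\ge1}(W^{2k+1})_{ij}\le Cs\mu^3+Z_{ij},\qquad \|Z\|_F\le C\|E\|_F^2\,\big\|(|E|-\mu)_+\big\|_F .
$$

Omitted edges below $\mu$ cause a uniformly small bias. Larger ones cause a bias whose Frobenius norm is a small fraction of their own excess over $\mu$. This makes the screening iteration contract.

**Lemma 3.4** (Statistical error). *Suppose that Assumptions 1 and 2 hold. Fix $V$ and $\hat B$ with $|V|\le4s$ and $\|\hat B-B\|_F+\|E(V)\|_F\le r\le c$. If $x\ge1$, $n_0\ge C(sL+x)$ and $n\ge CLx$, then with probability at least $1-Ce^{-x}$,*
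$$
|\tilde b_V(i,j,\ell)-b_V(i,j,\ell)|\le C\sqrt{x/n}+Cr\sqrt{x/n_0}.
$$

**Assumption 3** (Sample size). We have $d\ge T^\zeta$ and $s\log d\,(\log T)^2\le c_0N$, for a sufficiently small constant $c_0$.

Up to the factor $(\log T)^2$, this is the sample size that the lasso needs. The lower bound on $d$ only lets us write $\log d$ in place of $\log(dT)$. Put $a_1=3/2$, and $a_p=1$ for $p\ge2$.

**Theorem 3.5** (Estimation error). *Fix $\alpha\in(0,1/2)$. Under Assumptions 1–3, for large $T$ and with probability at least $1-\alpha$,*
$$
|\hat b-b|\le C\Big\{\frac1{\sqrt T}+\frac{\sqrt{s\log d\,\log T}}{N}+s\Big(\frac{\log d}N\Big)^{a_p}\Big\}. \tag{7}
$$
*If $p=1$, then $\|\tilde B-B\|_\infty\le C\sqrt{\log d/N}$ with probability tending to one.*

For $N=\lfloor T/2\rfloor$, the middle term of (7) is $O(T^{-1/2})$. The entrywise bound means that thresholding $\tilde B$ finds every edge larger than a constant times $(\log d/T)^{1/2}$, with no false positives, even when there are many weaker edges.

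To build a Wald interval, let $\hat\sigma_1^2$ and $\hat\sigma_2^2$ be the averages of $R_t^2$ and $\hat\xi_tz_t$ over the final run.

**Theorem 3.6** (Asymptotic normality). *Let $p=1$ and $d\ge T^\zeta$, and suppose that*
$$
\kappa=\frac{s\log d\,\{\sqrt{\log d}+(\log T)^2\}}{T}\to0 .
$$
*With $N=\lceil\kappa^{1/3}T\rceil$, the statistic $\sqrt T(\hat b-b)\hat\sigma_2/\hat\sigma_1$ converges in distribution to $N(0,1)$, uniformly over $\Theta_1(s)$. Moreover, $\hat\sigma_j^2-\sigma_j^2\to0$ in probability for $j=1,2$.*

### 3.3 Optimality

Our lower bounds rest on the fact that weakly connected nodes cannot be located among many isolated ones. The chi-square method behind the next lemma is that of Ren et al. (2015) and Cai and Guo (2017), applied here to whole trajectories.

**Lemma 3.7** (Weakly connected nodes). *Let $\theta\in\Theta_p(s)$, and let $O,H$ be disjoint sets of nodes with $|O|\le d/2$ and $|H|=m\le d^{1/2-\zeta}$. Suppose that all edges have both endpoints in $O\cup H$ and that $\sigma_j^2=1$ for $j\notin O$. Suppose also that each row and column of each $B_k$ indexed by $H$ has Euclidean norm at most $\delta$, where $\delta^2\le c\min\{\log d/T,\,1/m\}$.*

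*Let $P_0$ be the law under which $Y_O$ is distributed as under $\theta$ and the other series are independent standard Gaussian white noise. There is a mixture of relabelings of $\theta$, each fixing $O$ pointwise, whose total variation distance from $P_0$ tends to zero as $d\to\infty$.*

Let $\mathcal L_p(s)$ be the infimum of $\sup_{\theta\in\Theta_p(s)}\mathbb E_\theta[\text{length}]$ over all intervals that cover $b$ with probability at least $1-\alpha$ throughout $\Theta_p(s)$.

**Theorem 3.8** (Minimax length). *Suppose that Assumption 3 holds with $N=\lfloor T/2\rfloor$ and that $s\le d^{1/2-\zeta}$. Then, as $T\to\infty$,*
$$
\mathcal L_p(s)\asymp\frac1{\sqrt T}+s\Big(\frac{\log d}T\Big)^{a_p}.
$$
*The upper bound does not need $s\le d^{1/2-\zeta}$. For the lower bound, the second inequality of Assumption 3 can be weakened to $s\log d\le T$.*

Let $\Gamma=\operatorname{Cov}(Y_t)$. The classical variance for $b$ in a first-order model is $\sigma_1^2(\Gamma^{-1})_{22}$. Since $\Gamma\succeq D$, it is at most the variance $\sigma_1^2/\sigma_2^2$ in Theorem 3.6. For example, if the only edge is a self-loop of weight $\rho$ at node 2, the classical variance is $(1-\rho^2)\sigma_1^2/\sigma_2^2$. Our last result shows that beyond the barrier the larger variance is optimal, even locally.

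**Theorem 3.9** (Optimal variance). *Let $\theta^\circ$ consist of a fixed first-order model on nodes $1,\dots,q$, with $q\ge2$, and of $d-q$ independent standard white noise series. Suppose that it satisfies Assumption 2 with strict inequalities. Let $s\to\infty$, $s\log d/\sqrt T\to\infty$ and $s\le d^{1/2-\zeta}$. Then, for all $\eta,\lambda>0$,*
$$
\liminf_{T\to\infty}\ \inf_{\check b}\ \sup_{\theta\in\Theta_1(s):\ \|\theta-\theta^\circ\|_F\le\eta}P_\theta\big(\sqrt T|\check b-b|>\lambda\big)\ \ge\ P\big(|N(0,\sigma_1^2/\sigma_2^2)|>\lambda\big).
$$
*Here the infimum is over all estimators, and $\sigma_1^2,\sigma_2^2$ are the noise variances of $\theta^\circ$.*

## 4 Discussion

For sparse VARs with uncorrelated noise components, the lag order decides whether the square-root barrier is real. At order one it changes only the asymptotic variance. At higher orders it changes the rate. The restriction on the noise is also needed: Step III in the proof of Theorem 3.8 shows that an unknown sparse noise covariance restores the term $s\log d/T$ at order one.

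Our sparsity parameter counts all nonzero coefficients, including diagonal ones, as in Basu and Michailidis (2015). Much of the debiasing literature instead bounds the number of nonzero coefficients in each equation, and often allows correlated noise. Those results cover models outside $\Theta_1(s)$. Ours covers equations with far more than $\sqrt T$ nonzero coefficients.

A logarithmic gap remains at the edge of the range. If $\log d\ge(\log T)^{4+\zeta}$ and $s\le d^{1/2-\zeta}$, our bounds place the threshold for root-$T$ inference at $s\asymp T/(\log d)^{3/2}$. If $d$ is a large power of $T$, they place it between $T/(\log T)^3$ and $T/(\log T)^{3/2}$. Closing this gap would probably require reusing data across screening rounds. We have not studied the finite-sample performance of the algorithm.

# Appendix

## A Proof outlines

**Upper bounds.** We write the approximation error in terms of the Kalman gain for the omitted series. We then bound the Riccati recursion entrywise by a power series in $W^2$, which gives (6). The lasso makes the omitted edges small in Frobenius norm. By Lemma 3.3, each short screening round then halves their excess over the noise level. One long round reduces all of them to $O((\log d/N)^{1/2})$, and Lemma 3.3 bounds the remaining bias.

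**Lower bounds.** We connect nodes 1 and 2 through many weak paths, so that their joint law is exactly that of a model with one direct edge. Lemma 3.7 shows that these paths cannot be detected. The shortest suitable path has three edges if $p=1$ and two if $p\ge2$.

## B Proof of lemmas in Section 3

### Proof of Lemma 3.1

(a) On the unit circle, the spectral density $f=A^{-1}DA^{-*}$ has eigenvalues in $[M^{-1}(1+pM)^{-2},M^3]$. We normalize $f$ so that its Fourier coefficients are the autocovariances. The same bounds hold for every principal submatrix of the associated block Toeplitz matrix.

(b) Write the vectors $(u_t)_{t\le n}$ and $(v_t)_{t\le n}$ as $S_ug$ and $S_vg$, with $g$ standard Gaussian. By (a), $\|S_u\|_F^2\le Cn|u|^2$. Bounding the spectral densities of the two filters gives $\|S_u\|_2^2\le CL|u|^2$ and $\|S_v\|_2^2\le C|v|^2$. By Lemma E.2(a), applied to $S_u^\top S_v$, the centered sum is at most $C|u||v|(\sqrt{nx}+\sqrt L\,x)$ in absolute value. Now use $Lx\le n$.

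(c) Write $A(z)^{-1}=\sum_k\Psi_kz^k$ and $\rho=(1+1/M)^{-1}$. Cauchy's estimate gives $\|\Psi_k\|_2\le M\rho^k$. For $k\ge1$, the matrix $\Psi_k=\sum_lB_l\Psi_{k-l}$ has at most $s$ nonzero rows. Hence $\|\Psi_k\|_F^2\le sM^2\rho^{2k}$.

The future $(Y_t)_{t>L}$ depends on the past $(Y_t)_{t\le0}$ only through $X=(Y_{L+1},\dots,Y_{L+p})$. Given the past, $X$ is Gaussian. Its conditional covariance is deterministic, and by (a) and the Markov property it is at least $cI$. Its conditional mean $\bar X$ satisfies
$$
\mathbb E\|\bar X\|_2^2\le pM\sum_{k>L}\|\Psi_k\|_F^2\le Cs\rho^{2L}.
$$
The mutual information between past and future is therefore at most $Cs\rho^{2L}$. For large $C_0$, Pinsker's inequality shows that their joint law is within $T^{-2}$ of the product law. Apply this at each of the at most $T$ gaps. ∎

### Proof of Lemma 3.2

Let $H$ be the complement of $U$. Every entry of $B$ with an endpoint in $H$ is also an entry of $E$.

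**Step I: proof of (5).** The residual $\xi_t$ is uncorrelated with $w_t$ and with $\epsilon_{i,t}$, so
$$
b_V(i,j,\ell)-(B_\ell)_{ij}=\mathbb E\Big[\xi_t\sum_k(B_k)_{iH}Y_{H,t-k}\Big]\Big/\mathbb E[\xi_t^2].
$$
By Lemma 3.1(a), $\mathbb E[\xi_t^2]\in[c,C]$ and $|\xi|\le C$. On the unit circle, deleting the $UH$ and $HU$ blocks of $A$ changes $A$, and hence $A^{-1}$, by at most $C\|E\|_F$ in spectral norm. After the deletion the spectral density is block diagonal. Thus $\|f_{UH}\|_2\le C\|E\|_F$. The same bound holds for the cross-covariance matrix between any finite collections of distinct lags of $Y_U$ and of $Y_H$. Since $\sum_k\|(B_k)_{iH}\|_2^2\le\|E\|_F^2$, we obtain (5).

**Step II: the Kalman gain.** Let $p=1$. Number the times in the window $1,\dots,L$, so that the response is $Y_{i,L+1}$. Put
$$
F=B_{HH},\quad G=B_{UH},\quad \Omega=G^\top D_U^{-1}G,\quad P_k=\operatorname{Cov}(Y_{H,k}\mid Y_{U,1},\dots,Y_{U,k}).
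$$
Because $D$ is diagonal, the covariance of $(Y_{H,k+1},Y_{U,k+1})$ given $Y_{U,1},\dots,Y_{U,k}$ is
$$
\begin{pmatrix}D_H+FP_kF^\top&FP_kG^\top\\ GP_kF^\top&D_U+GP_kG^\top\end{pmatrix}.
$$
Let $Q(P)=P(I+\Omega P)^{-1}$. Gaussian conditioning and the Woodbury identity give
$$
P_{k+1}=\mathcal R(P_k),\qquad \mathcal R(P)=D_H+FQ(P)F^\top.
$$
They also show that the coefficient of $Y_{U,L}$ in $\mathbb E[Y_{H,L}\mid Y_{U,1},\dots,Y_{U,L}]$ is $FQ(P_{L-1})G^\top D_U^{-1}$. Since $Y_{i,L+1}=B_{iU}Y_{U,L}+B_{iH}Y_{H,L}+\epsilon_{i,L+1}$, we have
$$
b_V(i,j,1)-B_{ij}=\sigma_j^{-2}\,B_{iH}\,F\,Q(P_{L-1})\,B_{jH}^\top. \tag{8}
$$

**Step III: forgetting the initial covariance.** For small $\|E\|_F$, the map $\mathcal R$ preserves the set $\{0\preceq P\preceq2M^3I\}$, which contains $P_1$ and $D_H$. On this set $\|\Omega P\|_2\le1/2$. The identity
$$
Q(P)-Q(P')=(I+P\Omega)^{-1}(P-P')(I+\Omega P')^{-1}
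$$
shows that $Q$ is $4$-Lipschitz there. Hence $\mathcal R$ is $\frac12$-Lipschitz once $\|F\|_2^2\le1/8$. Let $P'_1=D_H$ and $P'_{k+1}=\mathcal R(P'_k)$. Replacing $P_{L-1}$ by $P'_{L-1}$ changes (8) by at most $C2^{-L}\le1/T$.

**Step IV: an entrywise bound.** Pad all blocks with zeros to size $d\times d$, and let $W_*=|E|+|E|^\top$. Then $|F|,|F^\top|,|G|,|G^\top|\le W_*$ and $|\Omega|\le MW_*^2$. Define power series with nonnegative coefficients by
$$
\varphi_1(x)=M,\qquad \psi_k(x)=\frac{\varphi_k(x)}{1-Mx\varphi_k(x)},\qquad \varphi_{k+1}(x)=M+x\psi_k(x).
$$
At $x_0=1/(4M^2)$, induction gives $\varphi_k(x_0)\le2M$ and $\psi_k(x_0)\le4M$. The coefficient of $x^l$ in $\psi_k$ is therefore at most $4M(4M^2)^l$. All these series converge at $W_*^2$, because $\|W_*\|_2^2\le4\|E\|_F^2<x_0$.

Expand $Q(P)=\sum_{l\ge0}P(-\Omega P)^l$. A second induction then gives $|P'_k|\le\varphi_k(W_*^2)$ and $|Q(P'_k)|\le\psi_k(W_*^2)$. Since $W=2MW_*$,
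$$
\big|\sigma_j^{-2}B_{iH}FQ(P'_{L-1})B_{jH}^\top\big|\le4M^2\sum_{l\ge0}(W_*^3W^{2l})_{ij}\le\sum_{k\ge1}(W^{2k+1})_{ij}.
$$
Together with Step III, this proves (6). ∎

### Proof of Lemma 3.3

Write $W=W_0+W_1$, where $W_0$ is formed from $\min(|E|,\mu)$ and $W_1$ from $(|E|-\mu)_+$. The matrix $W_0$ has at most $2s$ nonzero entries, each at most $4M\mu$.

A walk $i=v_0,v_1,\dots,v_{2k+1}=j$ is determined by the $k$ steps $(v_1,v_2),(v_3,v_4),\dots,(v_{2k-1},v_{2k})$. So at most $(2s)^k$ such walks have positive weight under $W_0$, and
$$
(W_0^{2k+1})_{ij}\le(2s)^k(4M\mu)^{2k+1}.
$$
When $s\mu^2$ is small, the sum over $k\ge1$ is at most $Cs\mu^3$.

Put $Z=\sum_{k\ge1}(W^{2k+1}-W_0^{2k+1})$, which is nonnegative. Telescoping each difference and using $\|W_0\|_F\le\|W\|_F\le4M\|E\|_F$, we get
$$
\|Z\|_F\le\sum_{k\ge1}(2k+1)\|W\|_F^{2k}\|W_1\|_F\le C\|E\|_F^2\,\|(|E|-\mu)_+\|_F. \qquad ∎
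$$

### Proof of Lemma 3.4

Let $v_t=R_t-\{b_V-(\hat B_\ell)_{ij}\}z_t$. Then
$$
\tilde b_V-b_V=\sum_t\hat\xi_tv_t\Big/\sum_t\hat\xi_tz_t. \tag{9}
$$
The variable $v_t$ equals $Y_{i,t}-b_Vz_t$ minus a linear function of $w_t$, so $\mathbb E[\xi_tv_t]=0$. By (5) and the definition of $r$, we can write $v_t=\epsilon_{i,t}+v'_t$, where $v'$ is a filter of order $p$ with $|v'|\le Cr$. Lemma 3.1(a) then gives $\|\mathbb E[w_tv_t]\|_2\le Cr$.

Let $\mathbf X$ be the matrix whose rows are the $n_0$ independent copies of $w_t$. It has at most $(4s+1)L$ columns. The Gaussian residual $\xi_t$ is independent of $w_t$, so with $\tau^2=\mathbb E[\xi_t^2]$,
$$
\hat\gamma-\gamma\mid\mathbf X\ \sim\ N\big(0,\tau^2(\mathbf X^\top\mathbf X)^{-1}\big).
$$
By Lemmas 3.1(a) and E.2(b), $\mathbf X^\top\mathbf X\succeq cn_0I$ with probability at least $1-e^{-x}$. Gaussian tail bounds now show that, with probability at least $1-Ce^{-x}$,
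$$
\|\hat\gamma-\gamma\|_2\le C\sqrt{\frac{sL+x}{n_0}},\qquad
\big|\mathbb E[\hat\xi_tv_t\mid\hat\gamma]\big|=\big|(\hat\gamma-\gamma)^\top\mathbb E[w_tv_t]\big|\le Cr\sqrt{\frac x{n_0}}. \tag{10}
$$
Condition on $\hat\gamma$, which is independent of the run, and apply Lemma 3.1(b) to both sums in (9). The numerator, divided by $n$, is at most $C\sqrt{x/n}+Cr\sqrt{x/n_0}$ in absolute value. The denominator, divided by $n$, is at least $\tau^2-C\|\hat\gamma-\gamma\|_2-C\sqrt{x/n}\ge\tau^2/2$. ∎

### Proof of Lemma 3.7

**Step I: the mixture.** Choose $m$ disjoint bins of nodes outside $O$, each of size $\lfloor d/(2m)\rfloor$. Move each node of $H$ to a uniformly random position in its own bin, independently of the others. For a placement $\pi$, let $P_\pi$ be the law of the trajectory and $\Sigma_\pi$ its covariance matrix. Let $\Sigma_0$ be the covariance matrix under $P_0$, and put
$$
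K_\pi=\Sigma_0^{-1/2}(\Sigma_\pi-\Sigma_0)\Sigma_0^{-1/2}.
$$
The matrix $\Sigma_0$ has eigenvalues in $[c,C]$. It is block diagonal, with the identity as its block outside $O$. Hence $K_\pi$ vanishes on the block of $O$, and its nonzero rows and columns belong to nodes in $O\cup\pi(H)$.

**Step II: the size of $K_\pi$.** Let $e_h$ be the coordinate vector of a node $h\in\pi(H)$. On the unit circle, $(A-I)e_h$ and $(A^*-I)e_h$ have norm at most $p\delta$, and $De_h=e_h$. It follows that $\|(f-I)e_h\|_2\le C\delta$.

The spectral densities under $P_\pi$ and $P_0$ therefore differ by at most $C\sqrt m\,\delta$ in Frobenius norm, which gives $\|K_\pi\|_2\le1/2$. By Parseval's identity, each column of $K_\pi$ belonging to a node of $\pi(H)$ has norm at most $C\delta$.

**Step III: the chi-square divergence.** For two placements $\pi,\pi'$, Gaussian integration gives
$$
\int\frac{dP_\pi\,dP_{\pi'}}{dP_0}=\det(I-K_\pi K_{\pi'})^{-1/2}.
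$$
Let $\Lambda=|\pi(H)\cap\pi'(H)|$, and let $\Pi$ be the projection onto the coordinates of $O\cup(\pi(H)\cap\pi'(H))$. By Step I, $K_\pi K_{\pi'}=K_\pi\Pi K_{\pi'}$ and $K_{\pi'}K_\pi=K_{\pi'}\Pi K_\pi$. Writing $\bar K=\Pi K\Pi$, Sylvester's identity yields
$$
\det(I-K_\pi K_{\pi'})=\det(I-\bar K_{\pi'}\bar K_\pi).
$$
By Step II and symmetry, $\|\bar K_\pi\|_F^2$ and $\|\bar K_{\pi'}\|_F^2$ are at most $C\Lambda T\delta^2$. Expanding the logarithm in traces,
$$
|\log\det(I-\bar K_{\pi'}\bar K_\pi)|\le2\|\bar K_{\pi'}\|_F\|\bar K_\pi\|_F\le C\Lambda T\delta^2\le\zeta\Lambda\log d .
$$
For independent placements, $\Lambda$ is binomial with $m$ trials and success probability at most $4m/d$. The chi-square divergence of the mixture from $P_0$ is thus at most
$$
(1+4md^{\zeta-1})^m-1\le\exp(4d^{-\zeta})-1\to0. \qquad ∎
$$

## C Proof of Theorems 3.5 and 3.6

### Proof of Theorem 3.5

Put $\delta=\sqrt{\log d/N}$. Assumption 3 says that $s\delta^2(\log T)^2\le c_0$.

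**Step I: selection and the initial set.** Let $\tilde B$ be any array, and put $e=|\tilde B-B|$. Call an entry *selected* if it is among the $s$ largest entries of $|\tilde B|$. Since $B$ has at most $s$ edges, there is an injection $\iota$ from the unselected edges into the selected entries at which $B$ vanishes. For an unselected edge $a$,
$$
|B_a|\le e_a+|\tilde B_a|\le e_a+|\tilde B_{\iota(a)}|=e_a+e_{\iota(a)}. \tag{11}
$$
If $V\supseteq\mathcal V(\tilde B)$, every nonzero entry of $E(V)$ is an unselected edge.

Applied to the lasso, (11) gives $\|E(V_0)\|_F\le2\|\hat B-B\|_F$. All later sets $V$ contain $V_0$ and have at most $4s$ elements. By Lemma E.1, with probability tending to one they all satisfy the hypothesis of Lemma 3.4 with $r=C\sqrt s\,\delta$. Note that $r^2L\le1$.

**Step II: noise in the screening rounds.** Let $p=1$. A batch of length $n'$ has $n\asymp n'$ and $n_0\asymp n'/L$, and $n'\ge cN/J$. The sample size conditions of Lemma 3.4 hold with $x=3\log d$, because Assumption 3 gives $N/(JL)\ge C(sL+\log d)$.

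Each batch is independent of $\hat B$ and of the current $V$. Take a union bound over the $d^2$ entries and the $J+1$ rounds. With probability tending to one,
$$
\max_{i,j}|\tilde b_V(i,j,1)-b_V(i,j,1)|+\frac1T\le
\begin{cases}\nu:=C\sqrt J\,\delta&\text{in rounds }1,\dots,J,\\ C\delta&\text{in round }J+1.\end{cases}
$$

**Step III: contraction.** Put $\mu=4\nu$ and $X(V)=\|(|E(V)|-\mu)_+\|_F$. By Assumption 3, $s\mu^2$ is small enough that the term $Cs\mu^3$ in Lemma 3.3 is at most $\mu/4$. In each of the first $J$ rounds, Lemmas 3.2 and 3.3 then give
$$
|\tilde B-B|\le\mu/2+Z,\qquad \|Z\|_F\le Cr^2X(V).
$$
Let $V'$ be the updated set. By (11), each nonzero entry of $E(V')$ satisfies $|B_a|\le\mu+Z_a+Z_{\iota(a)}$. Hence
$$
X(V')\le2\|Z\|_F\le X(V)/2 .
$$
Initially $X(V_0)\le r\le1$. After $J$ rounds, $X(V)\le1/T\le\mu$, so $\|E(V)\|_\infty\le2\mu$.

**Step IV: the long round.** Apply Lemma 3.3 with $2\mu$ in place of $\mu$, so that $Z=0$. In round $J+1$,
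$$
\|\tilde B-B\|_\infty\le C\delta+Cs\mu^3\le C\delta(1+s\delta^2J^{3/2})\le C\delta .
$$
This is the second claim of the theorem. By (11), the final set satisfies $\|E(V)\|_\infty\le C\delta$. One more application of Lemmas 3.2 and 3.3 gives
$$
|b_V(1,2,1)-b|\le Cs\delta^3+1/T. \tag{12}
$$

**Step V: conclusion.** For $p\ge2$, (5) and Step I give $|b_V(1,2,\ell)-b|\le Cs\delta^2$ in place of (12). In the last step of the algorithm, $n\asymp T$ and $n_0\asymp N/L$. Apply Lemma 3.4 with a constant $x$ that is large enough for the level $\alpha$. The statistical error is at most $CT^{-1/2}+Cr\sqrt{L/N}$. Adding the two errors proves (7). ∎

### Proof of Theorem 3.6

Consider any sequence of models in $\Theta_1(s)$. The choice of $N$ gives $N/T\to0$ and
$$
\frac{s\log d\,(\log T)^2}N\le\kappa^{2/3},\qquad \sqrt T\,s\delta^3\le\kappa^{1/2},\qquad \sqrt T\,r\sqrt{L/N}\le C\kappa^{1/6}.
$$
So Assumption 3 holds. The bias in (12) and the conditional mean in (10) are both $o_P(T^{-1/2})$, and $\|\hat\gamma-\gamma\|_2=o_P(1)$.

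Write $z_t=B_{2U}Y_{U,t-2}+B_{2H}Y_{H,t-2}+\epsilon_{2,t-1}$. The first term is a linear function of $w_t$. The last is independent of $w_t$, because $D$ is diagonal. Hence $\xi_t-\epsilon_{2,t-1}$ is the residual of $B_{2H}Y_{H,t-2}$ on $w_t$, and has variance at most $Cr^2$. By Lemma 3.1(a),
$$
\hat\xi_t=\epsilon_{2,t-1}+u_t,\qquad v_t=\epsilon_{1,t}+v'_t,
$$
where $u$ and $v'$ are filters of orders at most $L$ and $1$, and $|u|+|v'|=o_P(1)$. Apply Lemma 3.1(b) to the terms involving $u$ or $v'$. Using (9), we get $\hat\sigma_2^2=\sigma_2^2+o_P(1)$ and
$$
\sqrt T(\hat b-b)=\frac1{\sigma_2^2\sqrt n}\sum_t\epsilon_{2,t-1}\epsilon_{1,t}+o_P(1).
$$
In the same way, $\hat\sigma_1^2=\sigma_1^2+o_P(1)$. The variables $\epsilon_{2,t-1}\epsilon_{1,t}/(\sigma_1\sigma_2)$ are independent products of two independent standard normals. The central limit theorem completes the proof. ∎

## D Proof of Theorems 3.8 and 3.9

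### Proof of Theorem 3.8

For the upper bound, take the interval centered at $\hat b$ whose radius is the right side of (7).

For the lower bound, let $\theta_\Delta$ be the model whose only edge is $(B_\ell)_{12}=\Delta$, with $\sigma_1^2=1-\Delta^2$ and all other noise variances equal to one. Under $\theta_\Delta$, the pairs $(Y_{1,t},Y_{2,t-\ell})$ are independent over $t$, with unit variances and covariance $\Delta$.

Suppose that the law of $\theta_\Delta$ is within total variation distance $(1-2\alpha)/2$ of a mixture of models in $\Theta_p(s)$ with $b=0$. Under $\theta_\Delta$, a valid interval then contains both $0$ and $\Delta$ with probability at least $(1-2\alpha)/2$. Hence $\mathcal L_p(s)\ge c\Delta$.

**Step I: the parametric term.** The Kullback–Leibler divergence of $\theta_\Delta$ from $\theta_0$ is at most $-\frac T2\log(1-\Delta^2)$. By Pinsker's inequality, we may take $\Delta=c/\sqrt T$.

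**Step II: the sparsity term.** Let $m=\lfloor s/3\rfloor$ and $\delta^2=c\log d/T$, with $c$ small. For each $k\le m$, add the following edges of weight $\delta$, using new nodes $g_k,h_k$ with unit noise variance.

| Case | Edges | $\Delta=\operatorname{Cov}(Y_{1,t},Y_{2,t-\ell})$ |
|---|---|---|
| $p=1$ | $g_k\to2$, $g_k\to h_k$, $h_k\to1$ | $m\delta^3$ |
| $p\ge2$, $\ell=1$ | $g_k\to2$ at lag $1$, $g_k\to1$ at lag $2$ | $m\delta^2$ |
| $p\ge2$, $\ell\ge2$ | $2\to g_k$ at lag $1$, $g_k\to1$ at lag $\ell-1$ | $m\delta^2$ |

Choose $\sigma_1^2$ and $\sigma_2^2$ so that $Y_{1,t}$ and $Y_{2,t}$ have variance one. Since $s\delta^2\le c$, these noise variances lie in $[1/2,1]$ and $\|B\|_F$ is small. The model therefore belongs to $\Theta_p(s)$, and it has $b=0$.

In each case, the pairs $(Y_{1,t},Y_{2,t-\ell})$ for different $t$ are functions of disjoint sets of noise variables. Thus the first two series have exactly the same law as under $\theta_\Delta$. Lemma 3.7 with $O=\{1,2\}$ supplies the required mixture, and $\Delta\asymp s(\log d/T)^{a_p}$. This proves the theorem.

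**Step III: correlated noise.** We also verify the claim made in Section 4. Let $p=1$. Take edges $g_k\to1$ of weight $\delta$ and noise covariances $\operatorname{Cov}(\epsilon_{g_k,t},\epsilon_{2,t})=\delta$, and normalize the variances as above. The first two series then have the law of $\theta_\Delta$ with $\Delta=m\delta^2$. The proof of Lemma 3.7 is unchanged when $De_h=e_h$ is replaced by $\|(D-I)e_h\|_2\le\delta$. So the lower bound $cs\log d/T$ holds once such noise covariances are allowed. ∎

### Proof of Theorem 3.9

Let $O=\{1,\dots,q\}$. Fix $h\in\mathbb R$, and put
$$
\Delta=h/\sqrt T,\qquad m=\lfloor s/(2q+2)\rfloor,\qquad \delta=\sqrt{|\Delta|/m}.
$$
Modify $\theta^\circ$ as follows.

- Add $\Delta$ to $B_{12}$, and subtract $|\Delta|$ from $\sigma_1^2$.
- For $k\le m$, take a node $g_k\notin O$ and let $Y_{g_k,t}=\delta B^\circ_{2O}Y_{O,t-1}+\epsilon_{g_k,t}$.
- Add an edge $g_k\to1$ of weight $-\operatorname{sign}(h)\,\delta$ for each $k\le m$.

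For large $T$, the new model has at most $q^2+(q+1)m\le s$ edges. Its Frobenius distance from $\theta^\circ$ is $O(|\Delta|^{1/2})$, so it lies in the stated neighborhood within $\Theta_1(s)$. The same is true of its relabelings.

Eliminate the nodes $g_k$. The equations for nodes $2,\dots,q$ are unchanged, and
$$
Y_{1,t}=B^\circ_{1O}Y_{O,t-1}+\Delta\,(Y_{2,t-1}-B^\circ_{2O}Y_{O,t-2})+\epsilon'_{1,t}.
$$
Here the $\epsilon'_{1,t}$ are independent $N(0,\sigma_1^2)$ variables, independent of the past of $Y_O$ and of the other noise terms in $O$. Let $P_h$ be the law of this process together with $d-q$ independent white noise series.

We have $m\delta^2\to0$, and $\delta^2=o(\log d/T)$ because $s\log d/\sqrt T\to\infty$. By Lemma 3.7, $P_h$ is within $o(1)$ in total variation of a mixture of models in the neighborhood, all of which have $b=B^\circ_{12}+h/\sqrt T$.

The law of $(Y_{O,1},Y_{O,2})$ under $P_h$ converges in total variation to its law under $P_0$, since both are nondegenerate Gaussian laws of fixed dimension and the covariances converge. Hence, under $P_0$,
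$$
\log\frac{dP_h}{dP_0}=\frac h{\sigma_1^2\sqrt T}\sum_{t=3}^T\epsilon_{1,t}\epsilon_{2,t-1}-\frac{h^2\sigma_2^2}{2\sigma_1^2}+o_P(1).
$$
The family $(P_h)$ is therefore locally asymptotically normal with information $\sigma_2^2/\sigma_1^2$. For any finite set of values of $h$, the supremum in the theorem is at least the largest error probability under these $P_h$, minus $o(1)$. Lemma E.3 gives the result. ∎

## E Useful lemmas

**Lemma E.1** (Basu and Michailidis, 2015, Propositions 4.1–4.3). *Suppose that Assumptions 1 and 2 hold and that $n\ge Cs\log d$. Let $\hat B$ minimize the average squared prediction error over $n$ consecutive observations plus $\lambda$ times the sum of its absolute entries, where $\lambda=C\sqrt{\log d/n}$. Then $\|\hat B-B\|_F\le C\sqrt{s\log d/n}$ with probability at least $1-Cd^{-c}-Ce^{-cn}$.*

The constants in that paper depend on the eigenvalues of $D$ and on the extreme singular values, over the unit circle, of $A(z)$ and its companion form. Assumption 2 bounds all of these away from zero and infinity.

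**Lemma E.2** (Rudelson and Vershynin, 2013; Davidson and Szarek, 2001).

*(a) If $g$ is a standard Gaussian vector and $S$ is a square matrix, then $|g^\top Sg-\operatorname{tr}S|\le C(\|S\|_F\sqrt x+\|S\|_2x)$ with probability at least $1-2e^{-x}$.*

*(b) An $n\times m$ standard Gaussian matrix with $m\le n$ has smallest singular value at least $\sqrt n-\sqrt m-\sqrt{2x}$ with probability at least $1-e^{-x}$.*

**Lemma E.3** (Local asymptotic minimax theorem; van der Vaart and Wellner, 1996, Theorem 3.11.5). *Suppose that for every $h\in\mathbb R$, under $P_0$, $\log(dP_h/dP_0)=hS_T-h^2\mathcal I/2+o_P(1)$, where $S_T$ converges in distribution to $N(0,\mathcal I)$ and $\mathcal I>0$. Then, for any estimators $\hat h$ and any $\lambda>0$,*
$$
\sup_{\mathcal H\subset\mathbb R\text{ finite}}\ \liminf_{T\to\infty}\ \max_{h\in\mathcal H}P_h(|\hat h-h|>\lambda)\ \ge\ P\big(|N(0,\mathcal I^{-1})|>\lambda\big).
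$$
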